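\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\ord}{ord}
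\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title[Nonsolvable extensions ramified only above $p$]{Nonsolvable extensions of number fields ramified only above $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p\geq 5$ we show that every number field has a nonsolvable Galois extension unramified outside $p$. We deduce this from a Zariski density theorem for Hecke eigenvalues modulo $p$ in the cyclotomic tower.
\end{abstract}

\maketitle

\section{Introduction}

We prove a simple trace formula over the layers of the cyclotomic $\ZZ_p$-extension of $\QQ$, and we reduce it modulo $p$ to construct number fields unramified outside $p$. No condition is ever imposed at the infinite places.

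Gross \cite{Gr} conjectured that for each prime $p$ there is a nonsolvable Galois extension of $\QQ$ unramified outside $p$. For $p\geq 11$, Serre had obtained such fields from cusp forms of level one. The remaining primes were settled by explicit computations of Demb\'el\'e \cite{De} for $p=2$, Demb\'el\'e, Greenberg and Voight \cite{DGV} for $p=3,5$, and Dieulefait \cite{Di} for $p=7$. These constructions give finitely many fields for each $p$. They therefore leave open the same problem over an arbitrary number field, which may contain all of those fields. In group theoretic terms, the problem is to show that the Galois group $\Gamma$ of the maximal extension of $\QQ$ unramified outside $p$ has no open prosolvable subgroup. We solve it for all $p\geq 5$.

Fix a prime $p\geq 5$. Let $F_k$ be the subfield of degree $p^k$ of $\QQ(\mu_{p^{k+1}})$, let $F_\infty=\bigcup_k F_k$, and let $\Gamma_k\leq\Gamma$ be the open normal subgroup fixing $F_k$. For a finite place $w\nmid p$ of $F_\infty$, we write $\Frob_w\in\Gamma_k$ for a Frobenius element at the prime of $F_k$ below $w$.

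\begin{definition}
Let $e_0\geq 1$. A continuous representation $\rho:\Gamma_k\to\GL_2(\Fb)$ is \emph{$e_0$-large} if its projective image is conjugate to $\PSL_2(\FF_{p^e})$ or $\PGL_2(\FF_{p^e})$ for some $e\geq e_0$.
\end{definition}

\begin{theorem}\label{main}
Let $p\geq 5$. Let $w_1,\dots,w_r$ be distinct finite places of $F_\infty$ whose residue characteristics are not congruent to $0$ or $-1$ modulo $p$. Let $P\in\Fb[X_1,\dots,X_r]$ be nonzero and let $e_0\geq 1$. Then, for all sufficiently large $k$, there are at least $2^{\lfloor p^{k/20}\rfloor}$ pairwise nonisomorphic continuous representations $\rho:\Gamma_k\to\GL_2(\Fb)$ such that
\begin{enumerate}
\item $\rho$ comes from a Hilbert newform over $F_k$ of parallel weight $2$ and trivial character whose level is the prime above $p$,
\item $\rho$ is $e_0$-large,
\item $P(\tr\rho(\Frob_{w_1}),\dots,\tr\rho(\Frob_{w_r}))\neq 0$.
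\end{enumerate}
\end{theorem}

\begin{corollary}\label{gross}
Let $p\geq 5$. There are infinitely many $e$ such that $\PSL_2(\FF_{p^e})$ is a composition factor of a finite quotient of $\Gamma$. Every number field has a finite nonsolvable Galois extension unramified outside $p$.
\end{corollary}

\begin{remarks}\leavevmode
\begin{enumerate}
\item Part (3) of the theorem says that the tuples of Frobenius traces are Zariski dense as $k$ varies. It is an analogue modulo $p$ of the equidistribution of complex Hecke eigenvalues \cite{Se}.
\item The prime $p$ may be regular or irregular. For $p=5$ and $p=7$ we obtain a proof of Gross's conjecture that involves no computation. The argument does not cover $p=2$ or $p=3$.
\item Much more is known when further primes may ramify. Wiese \cite{Wie} then realizes infinitely many groups $\PSL_2(\FF_{p^e})$ over $\QQ$. With two ramified primes, Chenevier and Clozel \cite{CC}, following \cite{Ch}, show that every integer divides the order of the Galois group. Milne \cite[I.4]{Mi} asked whether this holds for $\Gamma$. We do not answer his question, but the corollary shows that every power of $p^2-1$ divides the order of $\Gamma$.
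\end{enumerate}
\end{remarks}

We return to Theorem \ref{main} and prove both results in \S\ref{Sp}. The suggestion to enlarge the base field is due to Gross and was first carried out in \cite{De}. Wiles \cite{Wi} used the trace formula modulo a prime in the other direction, passing from eigenforms to class numbers. As in the simple trace formula of Deligne and Kazhdan \cite{DKV}, we remove geometric terms by a choice of test functions at auxiliary primes. Here, however, those functions must be spherical, since no new ramification is allowed. A spherical function at an auxiliary prime normally brings in more conjugacy classes than it removes. We show that high in the tower, auxiliary primes of small norm bring in no new classes at all (Proposition \ref{isolation}). For this we adapt an argument of Konyagin \cite{Ko} on fractional parts of powers. The pigeonhole principle then removes every term except the identity, whose coefficient is a $p$-adic unit.

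\section{Preliminaries}

\subsection{The cyclotomic tower}
We write $d=p^k$ and $F=F_k$. We let $\zeta$ be a root of unity of order $pd$ and put $L=\QQ(\zeta)$. The field $F$ is totally real. It has a single prime $\fp$ above $p$, with residue field $\FF_p$.

Let $q\neq p$ be a prime. Every prime of $F$ above $q$ has norm congruent to $q$ modulo $p$. The field $F_\infty$ has finitely many places above $q$, and for large $j$ the primes of $F_j$ above $q$ are inert in $F_k$ for all $k\geq j$. The prime $q$ splits completely in $F$ if and only if $q^{p-1}\equiv 1\pmod{pd}$.

\begin{lemma}\label{zeta}
The rational number $\zeta_F(-1)$ is a $p$-adic unit.
\end{lemma}

\begin{proof}
We have $\zeta_F(-1)=\prod_\psi L(-1,\psi)$, where $\psi$ runs over the characters of $\Gal(F/\QQ)$. Let $\omega$ be the Teichm\"uller character. Since $p\geq 5$, the character $\omega^2$ is nontrivial. By Iwasawa's theorem \cite[Theorems 5.11 and 7.10]{Wa2}, there is a power series $g\in\ZZ_p[[T]]$ such that
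$$
(1-\psi(p)p)L(-1,\psi)=L_p(-1,\omega^2\psi)=g\big(\psi(1+p)^{-1}(1+p)^{-1}-1\big)
$$
for all $\psi$. These numbers are therefore all congruent to $g(0)$ modulo the maximal ideal. For $\psi=1$ the value is $(p-1)/12$, which is a unit.
\end{proof}

\begin{lemma}\label{two}
There is a constant $C_0$, depending only on $p$, with the following properties.
\begin{enumerate}
\item The field $F$ has at most $C_0$ quadratic extensions unramified outside $p$.
\item If $V$ is a finite set of primes of $F$, then the totally positive elements of $F^\times$ with even valuation outside $V$ lie in at most $C_0 2^{|V|}$ square classes.
\end{enumerate}
\end{lemma}

\begin{proof}
Washington \cite{Wa1} proved that for an abelian number field $K$ and a prime $q\neq p$, the power of $q$ dividing the class number of $KF_k$ is bounded independently of $k$. We apply this with $K=\QQ(\sqrt{-1},\sqrt{p})$ and $q=2$.

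Let $A/F$ be a finite abelian $2$-extension, unramified outside $p$, with ramification index at most $2$ at $\fp$. The field $KF$ is totally complex and has ramification index $2$ over $\fp$. By Abhyankar's lemma, $AK/KF$ is unramified at all places. Hence $[A:F]$ is bounded. Tame inertia is cyclic, so we may take $A$ to be the compositum of the extensions in (1). This proves (1). Taking $A$ inside the narrow Hilbert class field shows that the $2$-part of the narrow class number $h^+_F$ is bounded.

For (2), it suffices to treat $V=\emptyset$, since the parities of the valuations in $V$ account for a factor of at most $2^{|V|}$. If $\delta$ is totally positive and $(\delta)=\fb^2$, send $\delta$ to the class of $\fb$ in the $2$-torsion of the narrow class group. This map is a homomorphism. Each element of its kernel is a square times a totally positive unit. The totally positive units form $h_F^+/h_F$ square classes, and this number is a power of $2$ dividing $h_F^+$. Both factors are therefore bounded.
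\end{proof}

\subsection{Cyclotomic integers of bounded size}
For $\beta\in L$, let $\|\beta\|$ be the largest absolute value of a conjugate of $\beta$. Put
$$
b_j(\beta):=d^{-1}\Tr_{L/\QQ}(\zeta^j\beta),\qquad j\in\ZZ/pd\ZZ.
$$
These rational numbers determine $\beta$, and $b_j(\zeta^i\beta)=b_{j+i}(\beta)$. The next lemma is an elementary case of the principle that a small cyclotomic integer is a short sum of roots of unity (see \cite{Lo}).

\begin{lemma}\label{sparse}
Let $B\geq 1$ be an integer. If $\beta\in\ZZ[\zeta]$ and $\|\beta\|\leq B$, then the $b_j(\beta)$ are integers, and at most $p^2B^2$ of them are nonzero. There are at most $(2pd+1)^{p^2B^2}$ such $\beta$.
\end{lemma}

\begin{proof}
The trace of a power of $\zeta$ is $0$, $-d$ or $(p-1)d$, so $b_j(\beta)\in\ZZ$. Parseval's identity on $\ZZ/pd\ZZ$ gives
$$
\sum_j b_j(\beta)^2=\frac{p}{d}\sum_{\sigma\in\Gal(L/\QQ)}|\sigma\beta|^2\leq p^2B^2.
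$$
Thus $(b_j(\beta))_j$ is a sum of $p^2B^2$ vectors, each of which is zero or plus or minus a standard basis vector of $\ZZ^{pd}$. Both bounds follow.
\end{proof}

\subsection{Definitions and notations}
Let $D$ be the quaternion algebra over $F$ ramified exactly at $\fp$ and at the real places. It exists because $d$ is odd. Let $G$ be the algebraic group $D^\times/F^\times$ over $F$, and let $\A^\infty$ be the ring of finite ad\`eles of $F$. Then $G(F)$ is discrete and cocompact in $G(\A^\infty)$.

For a prime $v\neq\fp$ of norm $q_v$, identify $G(F_v)$ with $\PGL_2(F_v)$ and put $U_v=\PGL_2(\OO_v)$. Put $U_\fp=G(F_\fp)$, which is compact, and $U=\prod_vU_v$. We give each $U_v$ volume $1$. Eichler's mass formula \cite[V.2]{Vi} gives
$$
\vol(G(F)\backslash G(\A^\infty))=2^{-d}(p-1)\,|\zeta_F(-1)|.
$$
The class number of $F$ does not appear because we have divided by the center. By Lemma \ref{zeta},
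\begin{equation}\label{mass}
\vol(G(F)\backslash G(\A^\infty))\in\ZZ_{(p)}^\times.
\end{equation}

For $v\neq\fp$ and $g\in G(F_v)$, let $n_v(g)$ be the distance by which $g$ moves the vertex of the Bruhat--Tits tree fixed by $U_v$. Equivalently, $n_v(g)$ is the valuation of the determinant of a primitive integral matrix representing $g$. For an integral ideal $\fm$ prime to $p$, let $S(\fm)$ be the characteristic function of
$$
\{g\in G(\A^\infty): n_v(g_v)=\ord_v(\fm)\text{ for all }v\neq\fp\}.
$$
The $S(\fm)$ form a $\ZZ$-basis of the Hecke ring $\HH$ of compactly supported $U$-biinvariant functions with integer values. Under convolution, $\HH$ is the polynomial ring in the elements $T_v:=S(v)$, and $S(v^j)$ is a monic polynomial of degree $j$ in $T_v$. We write $\HH(\fn)$ for the span of the $S(\fm)$ with $\fm\mid\fn$. It consists of the polynomials of degree at most $\ord_v(\fn)$ in each $T_v$. Counting the vertices on a sphere in the tree gives
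\begin{equation}\label{orth}
(S(\fm)*S(\fm'))(1)=
\begin{cases}
\prod_{v\mid\fm}(q_v+1)q_v^{\ord_v(\fm)-1}&\text{if }\fm=\fm',\\
0&\text{otherwise.}
\end{cases}
\end{equation}

Finally, let $\kappa:=\trd^2/\nrd$. This is a conjugation invariant function on $G$.

\begin{lemma}\label{kappa}
Let $\gamma\in G(F)$ with $\gamma\neq 1$. Then all conjugates of the number $\kappa(\gamma)$ lie in $[0,4)$. If $f\in\HH(\fn)$ and $f(x^{-1}\gamma x)\neq 0$ for some $x\in G(\A^\infty)$, then $\kappa(\gamma)\in\fn^{-1}$.
\end{lemma}

\begin{proof}
A noncentral Hamilton quaternion satisfies $\trd^2<4\nrd$, which gives the first claim. For $v\neq\fp$, a primitive integral representative shows that $\ord_v\kappa(g)\geq -n_v(g)$. In the division algebra $D_\fp$ we have $2\ord_\fp(\trd g)\geq\ord_\fp(\nrd g)$, so $\kappa$ is integral at $\fp$.
\end{proof}

\section{Orbital integrals}

Let $v$ be a finite place of $F$ and let $\gamma\in G(F_v)$ be semisimple and different from $1$. Let $Z_\gamma$ be the group of $F_v$-points of its connected centralizer. This group is $F_v[\gamma]^\times/F_v^\times$, where $F_v[\gamma]$ is the quadratic algebra generated by a representative of $\gamma$. We give the maximal compact subgroup of $Z_\gamma$ volume $1$ and put
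$$
O_\gamma(f_v):=\int_{Z_\gamma\backslash G(F_v)}f_v(x^{-1}\gamma x)\,dx,\qquad f_v\in C_c^\infty(G(F_v)).
$$

\begin{definition}
Let $v\neq\fp$. An element $\gamma\in G(F_v)$ is \emph{residually regular} if it has a representative whose trace is integral and whose determinant and discriminant are units. The algebra $F_v[\gamma]$ is then unramified. We put $\chi_v(\gamma)=1$ if it is split and $\chi_v(\gamma)=-1$ if it is a field.
\end{definition}

For $v\neq\fp$ and $\epsilon\in\{\pm1\}$, define
\begin{equation}\label{phi}
\varphi_v^\epsilon:=S(v^2)-(q_v+\epsilon)S(1).
\end{equation}
We use the same symbols for the components of these functions at $v$.

\begin{proposition}\label{orbital}
If $\gamma\in G(F_v)$ is residually regular, then
$$
O_\gamma(\varphi_v^\epsilon)=-(\chi_v(\gamma)+\epsilon).
$$
In particular, this orbital integral vanishes when $\chi_v(\gamma)\neq\epsilon$.
\end{proposition}

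\begin{proof}
Choose a representative as in the definition. The vertices fixed by $\gamma$ are the classes of lattices stable under $\OO_v[\gamma]$, and this ring is the maximal order of $F_v[\gamma]$. A vertex at distance $i$ from the fixed set is moved by distance $2i$.

If $\chi_v(\gamma)=-1$, there is one fixed vertex and $Z_\gamma$ is compact. Then $O_\gamma(S(v^j))$ is the number of vertices moved by distance $j$. This number is $1$ for $j=0$ and $q_v+1$ for $j=2$.

If $\chi_v(\gamma)=1$, the fixed set is a line. The group $Z_\gamma$ is the product of its maximal compact subgroup and a copy of $\ZZ$ acting simply transitively on the vertices of the line. Then $O_\gamma(S(v^j))$ is the number of $\ZZ$-orbits of vertices moved by distance $j$. This number is $1$ for $j=0$ and $q_v-1$ for $j=2$.

In both cases $O_\gamma(\varphi_v^\epsilon)=(q_v-\chi_v(\gamma))-(q_v+\epsilon)$.
\end{proof}

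\section{Geometric expansion}

Let $R$ be the representation of $\HH$ on the space of complex functions on the finite set $G(F)\backslash G(\A^\infty)/U$. For a factorizable $f=\otimes_vf_v\in\HH$, the trace formula for a compact quotient reads
\begin{equation}\label{TF}
\tr R(f)=\vol(G(F)\backslash G(\A^\infty))\,f(1)+\sum_{\{\gamma\}\neq\{1\}}a(\gamma)\prod_vO_\gamma(f_v).
\end{equation}
The sum is over the nontrivial conjugacy classes of $G(F)$. The $a(\gamma)$ are volume factors whose values we will not need. Our simple trace formula is the following.

\begin{theorem}\label{geometric}
Let $N\geq 1$ be an integer prime to $p$. Suppose that $k$ is sufficiently large in terms of $p$ and $N$, and put $t=\lfloor d^{1/20}\rfloor$. Then there exist
\begin{enumerate}
\item a prime $\ell\nmid N$ with $\ell\equiv 2\pmod p$ that splits completely in $F$,
\item a product $\fr$ of $t$ distinct primes of $F$ above $\ell$,
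\item an element $\Phi\in\HH$ and a unit $c\in\ZZ_{(p)}^\times$,
\end{enumerate}
such that
\begin{equation}\label{simple}
\tr R(f*\Phi)=c\,f(1)\qquad\text{for all }f\in\HH(N\fr^2).
\end{equation}
\end{theorem}

\noindent The proof rests on the fact that a small element of $L$ cannot have a nontrivial denominator of small norm.

\begin{proposition}\label{isolation}
Let $B\geq 1$ be an integer. Suppose that $k$ is sufficiently large in terms of $p$ and $B$, and put $m=\lfloor d^{1/8}\rfloor$. Let $\fa$ be an ideal of $\ZZ[\zeta]$, prime to $p$, of norm at most $2^m$. Then every $\beta\in\fa^{-1}$ with $\|\beta\|\leq B$ lies in $\ZZ[\zeta]$.
\end{proposition}

\noindent We first deduce the theorem from the proposition.

\begin{proof}[Proof of Theorem \ref{geometric}]
The constants $C_1,C_2,C_3$ below depend only on $p$ and $N$. Let $\mathcal{K}$ be the set of elements of $N^{-1}\OO_F$ all of whose conjugates lie in $(0,4)$. Lemma \ref{sparse} with $B=4N$ gives $|\mathcal{K}|\leq d^{C_1}$.

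We begin by choosing $\ell$. For $u\in\mathcal{K}$, the number $N^2u(4-u)$ is a nonzero algebraic integer of norm at most $(4N^2)^d$. Hence the integer
$$
\Delta:=2N\prod_{u\in\mathcal{K}}N_{F/\QQ}\big(N^2u(4-u)\big)
$$
has at most $d^{C_2}$ prime factors. Put $x_0=\exp(d^{1/20})$, so that $pd=p(\log x_0)^{20}$. By the Siegel--Walfisz theorem \cite[Chapter 22]{Da}, the number of primes $\ell\leq x_0$ with $\ell\equiv 2^d\pmod{pd}$ is asymptotic to $x_0/((p-1)d\log x_0)$. For large $k$ this exceeds $d^{C_2}$, so we can choose such a prime with $\ell\nmid\Delta$. Then $\ell\equiv 2\pmod p$ and $\ell^{p-1}\equiv 1\pmod{pd}$, so $\ell$ splits completely in $F$. For every $u\in\mathcal{K}$, both $u$ and $4-u$ are units at all primes above $\ell$.

Choose $3t$ distinct primes among the $d$ primes of $F$ above $\ell$. Call $2t$ of them $\fl_1,\dots,\fl_{2t}$, and let $\fr$ be the product of the other $t$. Put $\fa=(\fr\,\fl_1\cdots\fl_{2t})^2$. The norm of $\fa\ZZ[\zeta]$ is
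$$
\ell^{6t(p-1)}\leq\exp(6p\,d^{1/10}).
$$
For large $k$ this is at most $2^{\lfloor d^{1/8}\rfloor}$, so Proposition \ref{isolation} applies to $\fa\ZZ[\zeta]$ with $B=4N$.

Next we choose $\Phi$. Let $\mathcal{E}$ be the set of quadratic extensions of $F$ of one of the following two forms:
\begin{itemize}
\item $F(\sqrt{u(u-4)})$, with $u\in\mathcal{K}$;
\item $F(\sqrt{-\delta})$, with $\delta$ totally positive and of even valuation at all primes not dividing $Np\fr$.
\end{itemize}
The number of primes of $F$ dividing $Np$ is bounded independently of $k$. By Lemma \ref{two}(2), for large $k$ we have
$$
|\mathcal{E}|\leq d^{C_1}+C_32^t<2^{2t}.
$$
Each $E\in\mathcal{E}$ is unramified at every $\fl_i$. It therefore determines a vector in $\{\pm1\}^{2t}$, whose $i$th entry is $1$ if $\fl_i$ splits in $E$ and $-1$ if $\fl_i$ is inert. Some vector $(\epsilon_1,\dots,\epsilon_{2t})$ comes from no member of $\mathcal{E}$. Using this vector, define
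$$
\Phi:=\varphi_{\fl_1}^{\epsilon_1}*\cdots*\varphi_{\fl_{2t}}^{\epsilon_{2t}}.
$$

It remains to verify \eqref{simple}. By linearity we may assume that $f=S(\fm)$ with $\fm\mid N\fr^2$. Then $f*\Phi$ lies in $\HH(N\fa)$. It is factorizable, and its component at $\fl_i$ is $\varphi_{\fl_i}^{\epsilon_i}$. Let $\gamma\in G(F)$ with $\gamma\neq 1$. The term of $\gamma$ in \eqref{TF} vanishes unless $(f*\Phi)(x^{-1}\gamma x)\neq 0$ for some $x$, so suppose that this holds. By Lemma \ref{kappa}, we have $N\kappa(\gamma)\in\fa^{-1}$ and $\|N\kappa(\gamma)\|\leq 4N$. By Proposition \ref{isolation}, $N\kappa(\gamma)$ is an algebraic integer. Thus $\kappa(\gamma)\in\mathcal{K}$ or $\kappa(\gamma)=0$.

Suppose that $\kappa(\gamma)=u\in\mathcal{K}$. Then $\gamma$ has a representative of reduced trace $1$, reduced norm $1/u$ and discriminant $(u-4)/u$. Hence $F[\gamma]\in\mathcal{E}$, and $\gamma$ is residually regular at every $\fl_i$.

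Suppose that $\kappa(\gamma)=0$. Then a representative of $\gamma$ has square $-\delta$, where $\delta$ is its reduced norm and is totally positive. For $v\neq\fp$ we have
$$
\ord_v(\delta)\equiv n_v(x_v^{-1}\gamma x_v)\pmod 2.
$$
The right side is $0$ if $v\nmid N\fa$, and it is $0$ or $2$ if $v=\fl_i$. Hence $F[\gamma]\in\mathcal{E}$. At $\fl_i$ we can scale the representative so that $\delta$ is a unit. Since $\ell$ is odd, $\gamma$ is again residually regular at every $\fl_i$.

In both cases, our choice of signs gives an index $i$ with $\chi_{\fl_i}(\gamma)\neq\epsilon_i$. The orbital integral at $\fl_i$ vanishes by Proposition \ref{orbital}. Only the identity term of \eqref{TF} is left, and we obtain \eqref{simple} with
$$
c=\vol(G(F)\backslash G(\A^\infty))\prod_{i=1}^{2t}(\ell+\epsilon_i).
$$
Each $\ell+\epsilon_i$ is congruent to $1$ or $3$ modulo $p$. Together with \eqref{mass}, this shows that $c\in\ZZ_{(p)}^\times$.
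\end{proof}

\noindent We turn to the proposition.

\begin{proof}[Proof of Proposition \ref{isolation}]
Put $M=m^4$. There are $2^{m+1}$ polynomials of degree at most $m$ with coefficients in $\{0,1\}$, so two of them take the same value at $\zeta$ modulo $\fa$. Divide their difference by a sign and a power of $X$. We obtain a monic polynomial $g_1$ of degree at most $m$, with coefficients in $\{0,\pm1\}$, such that $g_1(0)\neq 0$ and $g_1(\zeta)\in\fa$. The same argument gives a polynomial $g_2$ of this kind with $g_2(\zeta^M)\in\fa$. Let $g\in\ZZ[X]$ be the monic greatest common divisor of $g_1(X)$ and $g_2(X^M)$. Then
\begin{equation}\label{bezout}
g(X)=A_1(X)g_1(X)+A_2(X)g_2(X^M)
\end{equation}
for some $A_1,A_2\in\QQ[X]$ of degree at most $mM$.

We claim that $g(\zeta)$ is a unit at all primes not above $p$. Let $\alpha$ be a root of $g$. It is a nonzero algebraic integer of degree at most $m$. All roots of $g_2$ have absolute value less than $2$, so all conjugates of $\alpha$ have absolute value less than $2^{1/M}\leq 1+m^{-4}$. By a theorem of Blanksby and Montgomery \cite{BM}, a nonzero algebraic integer of degree $n$ is a root of unity if all its conjugates have absolute value less than $1+(30n^2\log 6n)^{-1}$. For large $k$ it follows that $\alpha$ is a root of unity. Since its degree is less than $[L:\QQ]$, its order is not divisible by $pd$. The order of $\zeta/\alpha$ is therefore divisible by $p$, and so $\zeta-\alpha$ is a unit away from $p$. This proves the claim.

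The numbers $\beta_1=g_1(\zeta)\beta$ and $\beta_2=g_2(\zeta^M)\beta$ lie in $\ZZ[\zeta]$ and satisfy $\|\beta_i\|\leq(m+1)B$. Let $J\subset\ZZ/pd\ZZ$ be the set of $j$ such that $b_j(\beta_1)\neq 0$ or $b_j(\beta_2)\neq 0$. By Lemma \ref{sparse}, we have $|J|\leq 2p^2(m+1)^2B^2$. Since $d\geq m^8$, for large $k$ we have
$$
|J|\,(mM+m+1)<pd.
$$
Hence there is an integer $j_0$ such that none of $j_0,j_0+1,\dots,j_0+mM+m$ lies in $J$. Put $\beta'=g(\zeta)\beta$. By \eqref{bezout}, we have $\beta'=A_1(\zeta)\beta_1+A_2(\zeta)\beta_2$, and so
\begin{equation}\label{window}
b_j(\beta')=0\qquad\text{for }j_0\leq j\leq j_0+m.
\end{equation}

Write $g_1=\sum_ic_iX^i$. Since $g_1(\zeta)\beta'=g(\zeta)\beta_1\in\ZZ[\zeta]$, we have
$$
\sum_ic_i\,b_{j+i}(\beta')\in\ZZ\qquad\text{for all }j.
$$
The polynomial $g_1$ is monic of degree at most $m$. Starting from \eqref{window}, induction on $j$ shows that $b_j(\beta')\in\ZZ$ for all $j$. Thus $\beta'$ lies in the inverse different of $L$, so it is integral away from $p$. By the claim, $\beta$ is integral away from $p$. It is also integral above $p$, because $\fa$ is prime to $p$.
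\end{proof}

\section{Spectral expansion}\label{Sp}

The representation $R$ is a direct sum of characters $\lambda$ of $\HH$. Their values are algebraic integers, because $\HH$ preserves the functions with integer values. By the Jacquet--Langlands correspondence \cite{JL}, each $\lambda$ is of one of two kinds.
\begin{itemize}
\item There is a Hecke character $\eta$ of order at most $2$, unramified at all finite primes, such that $\lambda(T_v)=\eta(v)(q_v+1)$.
\item The $\lambda(T_v)$ are the eigenvalues of a Hilbert newform of parallel weight $2$, level $\fp$ and trivial character.
\end{itemize}

Fix a ring homomorphism from the algebraic integers to $\Fb$. Let $\Lambda$ be the set of distinct reductions of the characters $\lambda$, regarded as homomorphisms $\HH\otimes\Fb\to\Fb$. For each $\lambda\in\Lambda$ there is a continuous semisimple representation $\rho_\lambda:\Gamma_k\to\GL_2(\Fb)$ such that
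\begin{equation}\label{galois}
\tr\rho_\lambda(\Frob_v)=\lambda(T_v),\qquad\det\rho_\lambda(\Frob_v)=q_v\qquad(v\neq\fp).
\end{equation}
For the first kind this follows from class field theory. For the second kind, $\rho_\lambda$ is the semisimplified reduction of the $p$-adic representation attached to the newform \cite{Ca}. Distinct $\lambda$ give nonisomorphic $\rho_\lambda$.

Let $N,\fr,\Phi,c$ be as in Theorem \ref{geometric}. Reducing \eqref{simple} modulo $p$, we find $\mu_\lambda\in\Fb$ such that
\begin{equation}\label{modp}
\sum_{\lambda\in\Lambda}\mu_\lambda\,\lambda(f)=f(1)\qquad\text{for all }f\in\HH(N\fr^2)\otimes\Fb.
\end{equation}
Here $\mu_\lambda$ is $c^{-1}\lambda(\Phi)$ times the number of summands of $R$ that reduce to $\lambda$.

\begin{proposition}\label{spectral}
Let $w_1,\dots,w_r$ and $P$ be as in Theorem \ref{main}, and let $\fq_i$ be the prime of $F$ below $w_i$. For all sufficiently large $k$, there are at least $2^{\lfloor d^{1/20}\rfloor}$ elements $\lambda\in\Lambda$ such that
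$$
P(\lambda(T_{\fq_1}),\dots,\lambda(T_{\fq_r}))\neq 0.
$$
\end{proposition}

\begin{proof}
Let $s$ be the degree of $P$, and let $N$ be the $2s$th power of the product of the residue characteristics of the $w_i$. The integer $N$ does not depend on $k$. Take $k$ so large that the $\fq_i$ are distinct and Theorem \ref{geometric} applies.

The element $f_P:=P(T_{\fq_1},\dots,T_{\fq_r})$ of $\HH\otimes\Fb$ is nonzero. Choose $\fm\mid(\fq_1\cdots\fq_r)^s$ such that $S(\fm)$ has nonzero coefficient in $f_P$. The norms of the $\fq_i$ are not congruent to $0$ or $-1$ modulo $p$, so \eqref{orth} gives $(f_P*S(\fm))(1)\neq 0$. Moreover, $f_P*S(\fm)\in\HH(N)\otimes\Fb$.

For divisors $\fb,\fb'$ of $\fr$, apply \eqref{modp} to $f=f_P*S(\fm)*S(\fb)*S(\fb')$. Since $\fr$ is prime to $N$, we obtain
\begin{multline*}
\sum_{\lambda\in\Lambda}\mu_\lambda\,\lambda(f_P)\,\lambda(S(\fm))\,\lambda(S(\fb))\,\lambda(S(\fb'))\\
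=(f_P*S(\fm))(1)\cdot(S(\fb)*S(\fb'))(1).
\end{multline*}
Regard both sides as matrices indexed by $(\fb,\fb')$. We have $\ell+1\equiv 3\not\equiv 0\pmod p$. By \eqref{orth}, the right side is therefore an invertible diagonal matrix of size $2^t$, where $t=\lfloor d^{1/20}\rfloor$. Each term on the left has rank at most one, and it vanishes if $\lambda(f_P)=0$. Hence $\lambda(f_P)\neq 0$ for at least $2^t$ elements $\lambda$.
\end{proof}

The next lemma lets a single polynomial, independent of $k$, detect all small images.

\begin{lemma}\label{small}
Let $w\nmid p$ be a finite place of $F_\infty$ and let $e_0\geq 1$. There is an integer $n\geq 1$ such that the following holds for all sufficiently large $k$. If $\rho:\Gamma_k\to\GL_2(\Fb)$ is continuous, semisimple and not $e_0$-large, then the ratio of the eigenvalues of $\rho(\Frob_w)$ is an $n$th root of unity.
\end{lemma}

\begin{proof}
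Since $[F_k:F_j]$ is odd, the map $E\mapsto EF_k$ is injective on quadratic extensions of $F_j$. By Lemma \ref{two}(1), we can therefore fix $j$ with the following property: for all $k\geq j$, every quadratic extension of $F_k$ unramified outside $p$ is $EF_k$ for such an extension $E$ of $F_j$. Enlarging $j$, we may assume that the prime of $F_j$ below $w$ is inert in every $F_k$. Let $\mathcal{F}$ consist of $F_j$ and its finitely many quadratic extensions unramified outside $p$. Let $h$ be the product of the class numbers of the fields in $\mathcal{F}$, and put
$$
n=60\,h\,(p^2-1)\prod_{1\leq e<e_0}|\PGL_2(\FF_{p^e})|.
$$

Let $k\geq j$ and let $\rho$ be as in the statement. By Dickson's classification of the finite subgroups of $\PGL_2(\Fb)$ (see \cite[Theorem 2.47]{DDT}), one of the following holds:
\begin{itemize}
\item the projective image of $\rho$ is $A_4$, $S_4$ or $A_5$, or it is $\PSL_2(\FF_{p^e})$ or $\PGL_2(\FF_{p^e})$ with $e<e_0$;
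\item $\rho$ is a sum of two characters on an open subgroup of index at most $2$.
\end{itemize}
In the first case, the exponent of the projective image divides $n$.

In the second case, $\rho$ becomes a sum $\psi_1\oplus\psi_2$ over $EF_k$ for some $E\in\mathcal{F}$. The characters $\psi_i$ are unramified outside $p$. They have order prime to $p$, so they are at most tamely ramified at the primes above $p$, whose residue fields are $\FF_p$ or $\FF_{p^2}$. Let $\mathfrak{Q}$ be a prime of $E$ above the prime of $F_j$ below $w$. It remains prime in $EF_k$, because $[E:F_j]\leq 2$ is prime to $p$. Write $\mathfrak{Q}^h=(a)$ with $a\in E$. The element $a^{p^2-1}$ is positive at all real places and congruent to $1$ modulo every prime above $p$. By class field theory,
$$
\psi_i(\Frob_{\mathfrak{Q}})^{h(p^2-1)}=1.
$$
The Frobenius element $\Frob_{\mathfrak{Q}}$ of $EF_k$ is conjugate in $\Gamma_k$ to $\Frob_w$ or to $\Frob_w^2$. Hence both eigenvalues of $\rho(\Frob_w)$ are $n$th roots of unity.
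\end{proof}

\noindent We are ready for Theorem \ref{main}, whose statement we recall.

\begin{theorem}
Let $p\geq 5$. Let $w_1,\dots,w_r$ be distinct finite places of $F_\infty$ whose residue characteristics are not congruent to $0$ or $-1$ modulo $p$. Let $P\in\Fb[X_1,\dots,X_r]$ be nonzero and let $e_0\geq 1$. Then, for all sufficiently large $k$, there are at least $2^{\lfloor p^{k/20}\rfloor}$ pairwise nonisomorphic continuous representations $\rho:\Gamma_k\to\GL_2(\Fb)$ such that
\begin{enumerate}
\item $\rho$ comes from a Hilbert newform over $F_k$ of parallel weight $2$ and trivial character whose level is the prime above $p$,
\item $\rho$ is $e_0$-large,
\item $P(\tr\rho(\Frob_{w_1}),\dots,\tr\rho(\Frob_{w_r}))\neq 0$.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $2\not\equiv 0,-1\pmod p$. After adding a place and renumbering if necessary, we may therefore assume that $w_1$ lies above $2$. Let $n$ be the integer given by Lemma \ref{small} for $w_1$ and $e_0$, and put
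$$
P_0(X)=\prod_{\xi\in\Fb,\ \xi^n=1}\big(X^2-2(2+\xi+\xi^{-1})\big).
$$
Apply Proposition \ref{spectral} to the nonzero polynomial $P_0(X_1)P(X_1,\dots,X_r)$. By \eqref{galois}, for large $k$ we obtain at least $2^{\lfloor p^{k/20}\rfloor}$ nonisomorphic representations $\rho_\lambda$ that satisfy (3) and have $P_0(\tr\rho_\lambda(\Frob_{w_1}))\neq 0$.

The matrix $\rho_\lambda(\Frob_{w_1})$ has determinant $2$. If $\xi$ is the ratio of its eigenvalues, then the square of its trace is $2(2+\xi+\xi^{-1})$. Hence $\xi^n\neq 1$, and Lemma \ref{small} gives (2). In particular $\rho_\lambda$ is irreducible, so $\lambda$ comes from a newform. This gives (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{gross}]
Let $e_0\geq 1$ and let $\rho$ be an $e_0$-large representation of some $\Gamma_k$. Let $M$ be the Galois closure over $\QQ$ of the fixed field of its kernel. Then $M$ is unramified outside $p$. The normal subgroup $\Gal(M/F_k)$ of $\Gal(M/\QQ)$ surjects onto the projective image of $\rho$. Hence the simple group $\PSL_2(\FF_{p^e})$ is a composition factor of $\Gal(M/\QQ)$ for some $e\geq e_0$. This proves the first assertion.

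Let $K$ be a number field with Galois closure $K'$ over $\QQ$. Choose $e_0$ so that $|\PSL_2(\FF_{p^{e_0}})|>[K':\QQ]$. The normal subgroup $\Gal(M/M\cap K')$ of $\Gal(M/\QQ)$ has index at most $[K':\QQ]$, so it still has the composition factor $\PSL_2(\FF_{p^e})$. It is contained in $\Gal(M/M\cap K)\cong\Gal(MK/K)$. Thus $MK/K$ is a nonsolvable Galois extension unramified outside $p$.
\end{proof}

\begin{thebibliography}{DGV}

\bibitem[BM]{BM} P. E. Blanksby and H. L. Montgomery, \emph{Algebraic integers near the unit circle}, Acta Arith. \textbf{18} (1971), 355--369.

\bibitem[Ca]{Ca} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 409--468.

\bibitem[Ch]{Ch} G. Chenevier, \emph{On number fields with given ramification}, Compos. Math. \textbf{143} (2007), 1359--1373.

\bibitem[CC]{CC} G. Chenevier and L. Clozel, \emph{Corps de nombres peu ramifi\'es et formes automorphes autoduales}, J. Amer. Math. Soc. \textbf{22} (2009), 467--519.

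\bibitem[DDT]{DDT} H. Darmon, F. Diamond and R. Taylor, \emph{Fermat's last theorem}, in Current Developments in Mathematics 1995, International Press, 1--154.

\bibitem[Da]{Da} H. Davenport, \emph{Multiplicative Number Theory}, 3rd ed., Graduate Texts in Math. \textbf{74}, Springer, 2000.

\bibitem[DKV]{DKV} P. Deligne, D. Kazhdan and M.-F. Vign\'eras, \emph{Repr\'esentations des alg\`ebres centrales simples $p$-adiques}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984, 33--117.

\bibitem[De]{De} L. Demb\'el\'e, \emph{A non-solvable Galois extension of $\QQ$ ramified at $2$ only}, with a supplement by J.-P. Serre, C. R. Math. Acad. Sci. Paris \textbf{347} (2009); arXiv:0811.4379.

\bibitem[DGV]{DGV} L. Demb\'el\'e, M. Greenberg and J. Voight, \emph{Nonsolvable number fields ramified only at $3$ and $5$}, Compos. Math. \textbf{147} (2011); arXiv:0906.4374.

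\bibitem[Di]{Di} L. V. Dieulefait, \emph{A non-solvable extension of $\QQ$ unramified outside $7$}, Compos. Math. \textbf{148} (2012); arXiv:1005.4209.

\bibitem[Gr]{Gr} B. H. Gross, \emph{Modular forms (mod $p$) and Galois representations}, Internat. Math. Res. Notices 1998, 865--875.

\bibitem[JL]{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic Forms on $\GL(2)$}, Lecture Notes in Math. \textbf{114}, Springer, 1970.

\bibitem[Ko]{Ko} S. V. Konyagin, \emph{Estimates for Gaussian sums and Waring's problem modulo a prime}, Trudy Mat. Inst. Steklov. \textbf{198} (1992), 111--124.

\bibitem[Lo]{Lo} J. H. Loxton, \emph{On the maximum modulus of cyclotomic integers}, Acta Arith. \textbf{22} (1972), 69--85.

\bibitem[Mi]{Mi} J. S. Milne, \emph{Arithmetic Duality Theorems}, Academic Press, 1986.

\bibitem[Se]{Se} J.-P. Serre, \emph{R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$}, J. Amer. Math. Soc. \textbf{10} (1997), 75--102.

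\bibitem[Vi]{Vi} M.-F. Vign\'eras, \emph{Arithm\'etique des alg\`ebres de quaternions}, Lecture Notes in Math. \textbf{800}, Springer, 1980.

\bibitem[Wa1]{Wa1} L. C. Washington, \emph{The non-$p$-part of the class number in a cyclotomic $\ZZ_p$-extension}, Invent. Math. \textbf{49} (1978), 87--97.

\bibitem[Wa2]{Wa2} L. C. Washington, \emph{Introduction to Cyclotomic Fields}, 2nd ed., Graduate Texts in Math. \textbf{83}, Springer, 1997.

\bibitem[Wie]{Wie} G. Wiese, \emph{On projective linear groups over finite fields as Galois groups over the rational numbers}, in Modular Forms on Schiermonnikoog, Cambridge Univ. Press, 2008, 343--350.

\bibitem[Wi]{Wi} A. Wiles, \emph{On class groups of imaginary quadratic fields}, J. London Math. Soc. \textbf{92} (2015), 411--426.

\end{thebibliography}

\end{document}
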